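# Symplectic cohomology is invariant under symplectic homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homeomorphism is called symplectic if it is locally a uniform limit of symplectic embeddings. We prove that such maps preserve the symplectic cohomology, and its growth rate, of stably polarizable Liouville manifolds with $b_1=0$. Consequently, for $n\ge6$, $\mathbb R^{2n}$ carries infinitely many finite type Weinstein structures, no two of which are symplectically homeomorphic.

The main step is a sheaf quantization of symplectic homeomorphisms that is valid in short action windows. A gap argument along the Liouville flow extends the resulting isomorphism to all actions.

## 1. Introduction

By the Eliashberg–Gromov theorem, a diffeomorphism that is a uniform limit of symplectomorphisms is symplectic. This motivates the following definition. An injective continuous map between symplectic manifolds of equal dimension is a *topological symplectic embedding* if, near each point, it is a uniform limit of smooth symplectic embeddings. A bijective one is a *symplectic homeomorphism*. These maps are the changes of chart of topological symplectic manifolds. A basic problem is to decide which symplectic invariants depend only on this underlying structure.

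Some local rigidity survives [HLS], while other features become flexible [BO]. Spectral norms and barcodes are $C^0$-continuous in many cases [BHS], and limits of Hamiltonian or contact diffeomorphisms admit sheaf quantizations [AI2, GV, AIKL]. These Floer- and sheaf-theoretic results start from a sequence of globally defined diffeomorphisms. When comparing two manifolds one cannot assume such a sequence, since any one of its terms would already be a symplectomorphism. One has only approximations on small charts, which need not agree on overlaps.

Cristofaro-Gardiner and Zhang [CZ] distinguish topological symplectic structures by the bi-Lipschitz structures they induce. Outside dimension four, however, bi-Lipschitz structures are unique, by Sullivan's theorem. To our knowledge it has remained open whether the exotic Stein structures on $\mathbb R^{2n}$ of [SS, M1, AS] stay distinct up to symplectic homeomorphism. Here we show that the invariant which separates them, symplectic cohomology, is an invariant of the topological symplectic structure. For smooth symplectomorphisms this invariance is classical [Se], and the analogue for wrapped Fukaya categories is recorded in [HS].

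We now fix terminology. Liouville manifolds are connected, complete and of finite type. Such a manifold $W$ is *stably polarizable* if $TW$ is stably the complexification of a real bundle. Fix a field $\mathbf k$. Call a connected space *admissible* if either

- $\mathbf k=\mathbb F_2$ and $H^1(-;\mathbb R)=0$, or
- $H_1(-;\mathbb Z)=H_2(-;\mathbb Z)=0$.

**Theorem I** (Theorem 8.2). *Let $W,W'$ be stably polarizable Liouville manifolds, with $W$ admissible. If there is a symplectic homeomorphism $W\to W'$, then*
$$SH^*(W;\mathbf k)\cong SH^*(W';\mathbf k)$$
*as graded vector spaces. The isomorphism and its inverse distort the action filtration by at most a constant factor. In particular the growth rates agree.*

Nothing is assumed about the homeomorphism at infinity. The polarization serves only to embed into a cotangent bundle, and admissibility only to glue local data. We do not remove these hypotheses, and we do not compare ring structures.

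Theorem I follows from a quantitative statement. For a closed connected manifold $Q$ and any open set $U\subset T^*Q$, let $S^c(U)$ be the part of action at most $c$ in the Hochschild cochains of the Tamarkin category of $U$. For Liouville domains this computes filtered symplectic cohomology [KSZ].

**Theorem II** (Theorem 7.2). *Let $X$ be an admissible Liouville manifold, exactly embedded as an open subset of $T^*Q$. Let $X_0$ be $X$, or the interior of a Liouville domain completing to $X$. Let $h:X_0\to T^*Q$ be a topological symplectic embedding. For Liouville domains $V\subset X_0$ completing to $X$, and $c>0$ not a Reeb period of $\partial V$, there are isomorphisms*
$$H^*S^c\big(h(V^\circ)\big)\cong SH^{<c}(V),$$
*natural in $V$ and $c$.*

In other words, the possibly very wild open set $h(V^\circ)$ has the same barcode as $V$.

The main difficulty is that $h$ does not come with a kernel. We resolve the identity functor, tensored with a short bar, into small wave packets. Each packet can be transported by $h$, and the results glue by ordinary descent. This compares $V$ and $h(V)$ in every sufficiently short action window (Theorem 6.3). The comparison shows that gaps in the action spectrum of $V$ persist for $h(V)$. Following these gaps along the Liouville flow shrinks any given action into the first window.

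Several ideas are borrowed. The commutator in Lemma 5.1 adapts a trick of [BHS]. Tensoring with a short bar is a form of Guillermou's doubling [Gu]. Letting a kernel that exists only microlocally act through its double is the device used for Lagrangian correspondences in [LNS]. The use of gaps, and of embeddings of high codimension, follows the pattern of [NS].

**Conventions.** Categories are stable $\infty$-categories and functors are derived. The superscript $a$ denotes the antipodal map of a cotangent bundle, or conjugation by it. Distances in cotangent bundles refer to a Sasaki metric.

## 2. Applications

**Corollary 2.1.** *For $n\ge6$, each of $\mathbb R^{2n}$ and $T^*S^n$ carries infinitely many finite type Weinstein structures, almost symplectomorphic to the standard one, no two of which are symplectically homeomorphic.*

*Proof.* Each manifold underlies a smooth affine variety whose symplectic cohomology is nonzero over every field. For $T^*S^n$ take the affine quadric, and for $\mathbb R^{2n}$ see [M1, AS]. By [AS, Theorem 1.3], for each prime $p$ there is an almost symplectomorphic finite type Weinstein manifold $W_p$ such that $SH^*(W_p;\mathbb F_q)=0$ exactly when $q=p$. These manifolds are 2-connected and have stably trivial tangent bundle, so Theorem I applies over every field. ∎

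**Corollary 2.2.** *Let $M$ be a closed connected manifold with $b_1(M)=0$ and $\dim M\ge3$. The flexible Weinstein manifold almost symplectomorphic to $T^*M$ is not symplectically homeomorphic to $T^*M$.*

*Proof.* Over $\mathbb F_2$, symplectic cohomology vanishes for the former [MS] and, by Viterbo's theorem, is nonzero for the latter. ∎

**Corollary 2.3.** *Let $V,V'$ be star-shaped domains in $\mathbb R^{2n}$, or fiberwise star-shaped domains in $T^*Q$ with $Q$ admissible. If their interiors are symplectically homeomorphic, then $SH^{<c}(V)\cong SH^{<c}(V')$, compatibly in $c$, for all $c>0$ outside the two period spectra.*

*Proof.* Let $aV$ denote the Liouville rescaling of $V$. As $a\uparrow1$, the sets $h(aV^\circ)$ and $aV'^\circ$ are mutually cofinal exhaustions of $V'^\circ$. By Theorem II, applying $H^*S^c$ gives eventually constant inverse systems with values $SH^{<c}(V)$ and $SH^{<c}(V')$. ∎

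## 3. Recollections on Tamarkin categories

### 3.1. Sheaves

For a manifold $M$, let $\mathcal T(M)$ be the category of sheaves of $\mathbf k$-modules on $M\times\mathbb R_t$ that are fixed by convolution with $\mathbf k_{[0,\infty)}$. The symbol $\otimes$ means tensor product along $M$ and convolution in $t$. We write $\mathcal Hom$ for the Hom enriched in $\mathcal T(\mathrm{pt})$, and $\langle F,G\rangle=\Gamma_c(M;F\otimes G)\in\mathcal T(\mathrm{pt})$.

The reduced microsupport $\mathrm{MS}(F)\subset T^*M$ is normalized so that $\mathrm{MS}(\mathbf k_{t\ge f})$ is the graph of $df$. Translation in $t$ is denoted $T_c$, with natural maps $\tau_c:F\to T_cF$ for $c\ge0$. A *shift* of $F$ is an object $T_cF[m]$.

Put $\beta_a=\mathbf k_{[0,a)}$. A *bar* of length $a$ is a shift of $\beta_a$. Then $F\otimes\beta_a$ is the fiber of $\tau_a$, so
$$F\otimes\beta_a\cong F\oplus T_aF[-1]\quad\text{if }\tau_a=0\text{ on }F.\tag{1}$$
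The object $\beta_a$ is dualizable, with dual $\beta_a^\vee=T_{-a}\beta_a[1]$.

We use the following standard facts.

**(T1) Projectors** [Ch, KSZ, Z]. For $\Omega\subset T^*M$ open, the objects with microsupport disjoint from $\Omega$ are closed under limits and colimits. The projector $P_\Omega$ onto their left orthogonal is given by a kernel, and $P_{\Omega\times\Omega'}=P_\Omega\boxtimes P_{\Omega'}$. Morphisms in the quotient category $\mathcal T(M;\Omega)$ are $\mathrm{Hom}_\Omega(F,G)=\mathrm{Hom}(P_\Omega F,G)$.

Kernels commute with restriction and integration in parameters. Hence, if every member of a family has microsupport disjoint from $\Omega$, so does its $\Gamma_c$ over the parameter space.

**(T2) Separation** [T, GS, GV]. We have $\mathrm{MS}(G)\cap\Omega=\varnothing$ if and only if $\mathrm{Hom}(F,G)=0$ for all $F$ whose microsupport is a compact subset of $\Omega$. Also $\langle F,G\rangle=0$ if $\mathrm{MS}(F)^a$ is compact and disjoint from $\mathrm{MS}(G)$.

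**(T3) Quantization** [GKS]. A compactly supported Hamiltonian isotopy ending at $\varphi$ gives an invertible kernel $K_\varphi$. It acts on $\mathcal T(S\times M)$ for any manifold $S$ and moves microsupports by $\mathrm{id}\times\varphi$. It preserves the class of sheaves that are simple along a smooth compact Legendrian.

**(T4) Distance** [GS, AI1, AI2, GV]. Let $d(F,G)$ be the infimum of those $\epsilon$ for which there are maps $F\to T_\epsilon G$ and $G\to T_\epsilon F$ whose two composites are $\tau_{2\epsilon}$.

- Kernels, restrictions and $\mathcal Hom$ do not increase $d$.
- Cauchy sequences converge, and $d(F,0)=0$ implies $F=0$. By (T1), the condition $\mathrm{MS}\cap\Omega=\varnothing$ therefore passes to limits.
- If the $ds$-component of the microsupport of a family $(F_s)_{s\in[0,1]}$ is bounded by $\epsilon$, then $d(F_0,F_1)\le C\epsilon$ for a universal $C$.

**(T5) Fourier transform** [T]. Fiberwise Fourier transform is an equivalence $\mathcal T(TQ)\simeq\mathcal T(T^*Q)$. It moves microsupports by the canonical symplectomorphism $T^*TQ\cong T^*T^*Q$, and takes the unit sheaf on the zero section to the constant sheaf. The same transform on a ball shows that an object whose microsupport over an open set lies in the zero section is locally constant there.

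Finally, $\mathrm{colim}_{a\downarrow0}\mathbf k_{[-a,\infty)}=\mathbf k_{[0,\infty)}$ and $\mathrm{colim}_{a\to\infty}\mathbf k_{[a,\infty)}=0$. Hence
$$\mathrm{Hom}(F,G)=\lim_{a\downarrow0}\mathrm{Hom}(F,T_aG),\qquad\lim_{c\to-\infty}\mathrm{Hom}(F,T_cG)=0.\tag{2}$$

**Lemma 3.1.** *Suppose $d(F_\nu,F)\to0$ and $d(F,G)=0$. Suppose there is $a_0>0$ such that every persistence module $a\mapsto\mathrm{Hom}^j(F_\nu,T_aF_\nu)$ is constant on $[0,a_0)$, of finite dimension $d_j$ independent of $\nu$. Then $\dim\mathrm{Hom}^j(F,F)=d_j$, and $F\cong G$.*

*Proof.* Let $M(a)=\mathrm{Hom}^j(F',T_aG')$ with $F',G'\in\{F,G\}$. By interleaving, $M(a')\to M(a)$ has rank $d_j$ whenever $0<a'<a<a_0$. Its image $I(a)$ is therefore independent of $a'$, and the spaces $I(a)$ map isomorphically to one another. By (2) and the Mittag-Leffler condition, $M(0)\to I(a)$ is an isomorphism.

An $\epsilon/2$-interleaving of $F$ and $G$, composed with $\tau_{\epsilon/2}$, thus lifts to maps $F\to G$ and $G\to F$. Their composites have the same image in $I(2\epsilon)$ as the identities, so they are the identities. ∎

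### 3.2. Symplectic cohomology

A *domain* in a Liouville manifold $X$ is a compact Liouville domain $V\subset X$ that completes to $X$. Let $r_V$ be its radial function, extended by zero on the core, and put $aV=\{r_V\le a\}$. The Reeb periods of $\partial V$ form a closed nowhere dense set. A pair $(V,c)$ with $c>0$ is *regular* if $c$ is not a period.

For a regular pair, $SH^{<c}(V)$ is the Floer cohomology of a Hamiltonian equal to $c\,r_V$ at infinity. Continuation maps make it covariant in $c$ and contravariant in $V$, and its colimit over $c$ is $SH^*(X)$. The map $SH^{<c}(aV)\to SH^{<c'}(a'V)$ is an isomorphism if $[c/a,c'/a']$ contains no period of $\partial V$.

Let $\Delta\in\mathcal T(Q\times Q)$ be the identity kernel. For $U\subset T^*Q$ open, set
$$S^c(U)=\mathrm{Hom}_{U^a\times U}(\Delta,T_c\Delta)=\mathrm{Hom}(P_U,T_c\Delta).$$

**Theorem 3.2** ([KSZ, Theorem 1.2], based on [GV, Appendix E]). *Let $X$ be exactly embedded as an open subset of $T^*Q$. Then $H^*S^c(V^\circ)\cong SH^{<c}(V)$, naturally in regular pairs $(V,c)$, and $S^c(V^\circ)=0$ for $c<0$.*

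**Remark 3.3.** The theorem is worded in [KSZ] for one pair at a time, with $c>0$ and the canonical primitive on $T^*Q$. We have stated the form that its proof provides. That proof writes $P_V$ as a colimit over Hamiltonians compactly supported in $V$. To each term it applies the comparison of [GV], which respects action and continuation maps.

This colimit is functorial in $V$ and $c$. Adding $df$ to the primitive does not change the actions of closed orbits, so any exact embedding will do. Cofinal Hamiltonians depending only on $r_V$ contribute no generators of negative action. For admissible $X$, any background twist of signs is trivial. Sections 4–6 do not use this theorem.

## 4. Wave packets

Let $Y$ be a closed Riemannian manifold and let $\eta>0$ be small. For $z=(q,p)\in T^*Y$, $u\in\mathbb R$ and $x\in Y$ near $q$, put $v=\exp_q^{-1}x$ and $w=(v,u)$. Let $e$ be the unit vector in the $u$ direction, and let $\psi(w)=|w-3\sqrt\eta\,e|^2-25\eta$.

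Define two families in $\mathcal T(Y)$, parametrized by $(z,u)\in T^*Y\times\mathbb R$:
$$E_{z,u}=\mathbf k_{\{|w|^2\le t-p\cdot v<\eta\}},\qquad E'_{z,u}=\mathbf k_{\{\psi(w)\le t+p\cdot v<0\}}\otimes\omega_Y[1].$$
Here $\omega_Y$ is the dualizing sheaf. Differentiating the boundary equations shows that $\mathrm{MS}(E_{z,u})$ and $\mathrm{MS}(E'_{z,u})^a$ lie within distance $C\sqrt\eta\,(1+|p|)$ of $z$. We write $E_O$ for the restriction of $E$ to parameters in $O\times\mathbb R$.

**Lemma 4.1.** *There is a natural isomorphism*
$$\Gamma_c\big(T^*Y\times\mathbb R;\,E\otimes\langle E',F\rangle\big)\cong F\otimes\beta_\eta .$$

*Proof.* We compute the kernel at $(x,y)$. The variable $p$ enters only through the factor $\mathbf k_{t\ge p\cdot(v_x-v_y)}$. A closed half-space has no compactly supported cohomology. So integrating over $p$ restricts the kernel to $x=y$, and contributes a twist that cancels $\omega_Y$.

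What remains depends on $q$ only through $d(q,x)$. In normal coordinates at $x$ it is $\Gamma_c(C\otimes C')[1]$, where $C=\mathbf k_{|w|^2\le t<\eta}$ and $C'=\mathbf k_{\psi\le t<0}$ live on Euclidean space.

On the ball $B=\{|w|^2\le\eta\}$ we have $\psi<0$. Thus $C\otimes C'$ is the fiber of $C\otimes\mathbf k_{t\ge\psi}\to C$. Clearly $\Gamma_c(C)=\beta_\eta$. The slice of $C\otimes\mathbf k_{t\ge\psi}$ at height $t$ is the constant sheaf on
$$\{w\in B:|w|^2+\psi\le t\}\setminus\{w\in B:\eta+\psi\le t\}.$$
Both sets are compact and convex. They become nonempty at the same value of $t$, because both functions attain their minimum on $B$ at $\sqrt\eta\,e$, where they agree. Hence $\Gamma_c(C\otimes\mathbf k_{t\ge\psi})=0$. ∎

**Lemma 4.2.** *Let $O\subset T^*Y$ be open and contractible.*

1. *$\mathrm{Hom}(E_O,T_aE_O)$ is $\mathbf k\cdot\tau_a$, in degree $0$, for $0\le a<\eta$. It vanishes for $a\ge\eta$.*
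2. *If $d(T_cE_O[m],E_O)<\epsilon<\eta/2$, then $m=0$ and $|c|\le\epsilon$.*

*Proof.* After changing variables to $(w,t-p\cdot v)$, the family $E_O$ is pulled back from $C$, so we may compute with $C$. It is the fiber of $\mathbf k_{t\ge f_0}\to\mathbf k_{t\ge f_1}$, where $f_0=|w|^2$ and $f_1=\max(|w|^2,\eta)$.

The complex $\mathrm{Hom}(\mathbf k_{t\ge f},\mathbf k_{t\ge g})$ is the cohomology of Euclidean space relative to $\{g<f\}$. For $a\ge0$ the sets $\{f_j+a<f_i\}$ are empty, except that $\{f_0+a<f_1\}$ is a ball when $a<\eta$. This gives the groups in (1) of the lemma. The stalk of $C$ at $w=0$ is $\beta_\eta$, which shows that $\tau_a$ generates, and also proves the second assertion. ∎

## 5. Local quantization

From now on $Y=Q\times Q$. A *quantized symplectomorphism* is a pair $(g,K)$, where $g=\varphi_1\times\varphi_2$ with $\varphi_i$ as in (T3), and $K=K_{\varphi_1}\boxtimes K_{\varphi_2}$. If $\varphi_1=\varphi_2^a$, then $K$ can be taken to be conjugation of kernels by $K_{\varphi_2}$, so that $K\Delta\cong\Delta$.

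### 5.1. Maps locally close to the identity

**Lemma 5.1.** *For $z$ in a compact subset of $T^*Y$ there are constants $L,r_0$ with the following property. Let $r<r_0$ and $\eta<r^2/L$, and let $O\subset B(z,r)$ be open and contractible. Suppose $(g_\nu,K_\nu)$ are quantized symplectomorphisms with $g_\nu\to\mathrm{id}$ uniformly on $B(z,Lr)$. Then suitable shifts of $K_\nu E_O$ converge to $E_O$.*

*Proof.* We drop the index $\nu$, and write $F\approx G$ when $d(F,G)\to0$. Conjugating by a shear $t\mapsto t+f(x)$, we may assume that $z$ is the origin of a cotangent chart.

Choose a Euclidean ball $B$ about the origin, of radius comparable to $r$, containing the microsupports of all members of $E_O$. Choose also an eye-shaped object
$$J=\mathbf k_{\{\kappa/2-f\le t<\kappa/2+f\}},$$
where $f$ is a constant multiple of $(\rho^2-|y|^2)^{3/2}$ on $|y|\le\rho$, and $f(0)=\kappa/2$. We arrange that $\mathrm{MS}(J)\subset B$ and that $\kappa$ is comparable to $r^2$. The object $J$ is simple along a smooth Legendrian sphere, has stalk $\beta_\kappa$ at $0$, and is killed by $\tau_a$ for $a>\kappa$. For $L$ large, $\kappa\ge\eta$ and $g^{\pm1}\to\mathrm{id}$ uniformly on $3B$.

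*Step 1: a commutator.* Let $R_s$, $s\in[0,1]$, be an isotopy of $Y\times Y$ that near the origin is the linear rotation from the identity to $(x,y)\mapsto(y,-x)$. Let $\theta$ be the Hamiltonian of its cotangent lift. For $F=E_O$ or $F=J$, consider the family
$$R_s^{-1}\,(K^{-1}\boxtimes1)\,R_s\,(KF\boxtimes J).$$
It equals $F\boxtimes J$ at $s=0$, and $KF\boxtimes K^{-1}J$ at $s=1$.

By (T3), the $ds$-component of its microsupport is $\pm\big(\theta(\zeta)-\theta((g^{-1}\times\mathrm{id})\zeta)\big)$, with $\zeta\in2B\times2B$. This tends to zero uniformly. By (T4),
$$KF\boxtimes K^{-1}J\approx F\boxtimes J.\tag{3}$$

*Step 2: barcodes.* Let $b$ and $b'$ be the stalks of $KJ$ and $K^{-1}J$ at generic points tending to $0$. By (T3) they are finite sums of bars, each of length at most $\kappa$. Taking $F=J$ in (3) gives $b\otimes b'\approx\beta_\kappa\otimes\beta_\kappa$.

By (1), the product of two bars consists of two bars of the smaller length. By stability of barcodes [BL], $b\otimes b'$ has two bars of length tending to $\kappa$, and the lengths of all its other bars tend to zero. Hence each of $b,b'$ has one bar of length tending to $\kappa$, and the lengths of its other bars tend to zero. So $b'\approx T_c\beta_\kappa[m]$ for suitable $c,m$.

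*Step 3: removing the bar.* Taking $F=E_O$ in (3) now gives $F'\otimes\beta_\kappa\approx E_O\otimes\beta_\kappa$, where $F'=T_cKE_O[m]$. Both sides split, by (1) and Lemma 4.2. Thus $\tau_{2\epsilon}$ on $E_O$ factors through $T_\epsilon(F'\oplus T_\kappa F'[-1])$, with $\epsilon\to0$.

By Lemma 4.2, one of the two summands, say $F''$, contributes a nonzero multiple of $\tau_{2\epsilon}$. After rescaling we obtain $\alpha:E_O\to T_\epsilon F''$ and $\alpha':F''\to T_\epsilon E_O$ with $\alpha'\alpha=\tau_{2\epsilon}$. Since $F''$ is a shift of $KE_O$, we have $\alpha\alpha'=\mu\tau_{2\epsilon}$ for a scalar $\mu$. Computing $\alpha'\alpha\alpha'\alpha$ in two ways gives $\mu=1$ once $4\epsilon<\eta$. Thus $F''\approx E_O$. ∎

### 5.2. Gluing

Let $h:U\to T^*Q$ be a topological symplectic embedding of an open set $U\subset T^*Q$, and put $\tilde h=h^a\times h$. Let $U_3\Subset U$ be open and admissible. Then $Z=U_3^a\times U_3$ is admissible too.

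The space of symplectic embeddings of a closed ball in Euclidean space is connected. It follows that, on a small ball, the approximations to $h$ extend to compactly supported Hamiltonian diffeomorphisms of $T^*Q$. By compactness, for all small $r$ and every $z\in\overline Z$, there are quantized symplectomorphisms $(g_\nu,K_\nu)$ with $g_\nu\to\tilde h$ uniformly on $B(z,(L+2)r)$.

If $g_\nu$ and $g'_\mu$ are two such sequences, a degree argument shows that $g_\nu^{-1}g'_\mu\to\mathrm{id}$ uniformly on compact subsets of the common domain of convergence. Fix $r$, and let $\eta<r^2/L$.

**Proposition 5.2.** *There is $\mathcal G\in\mathcal T(Z\times\mathbb R\times Y)$ with the following property. Whenever $O=B(z,r)\subset Z$, the restriction $\mathcal G|_O$ is a limit of shifts of the objects $K_\nu E_O$, along a subsequence. The same holds near every point of $Z$.*

*Proof.* Let $z\in\overline Z$ and $O=B(z,r)$. Apply Lemma 5.1 to $g_\nu^{-1}g_\mu$. After passing to a subsequence and shifting each term, the objects $K_\nu E_O$ form a Cauchy sequence. Call the limit $\mathcal G^z$. By Lemmas 3.1 and 4.2, its endomorphism complex over any smaller ball is $\mathbf k$, in degree $0$.

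Let $O'\subset Z$ be a small ball in $B(z,r)\cap B(z',r)$, and let $K_\nu,K'_\nu$ be the two shifted sequences. Lemma 5.1 gives $(c_\nu,m_\nu)$ with
$$d\big(K_\nu E_{O'},\,T_{c_\nu}K'_\nu E_{O'}[m_\nu]\big)\to0 .$$
Both sequences $K_\nu E_{O'}$ and $K'_\nu E_{O'}$ are Cauchy, so $(c_\nu,m_\nu)$ converges by Lemma 4.2. By Lemma 3.1, $\mathcal G^z\cong T_c\mathcal G^{z'}[m]$ over $O'$. The pair $(c,m)$ is unique, again by Lemma 4.2.

The local isomorphism classes of the shifts of the $\mathcal G^z$ therefore form an $(\mathbb R\times\mathbb Z)$-torsor on $Z$. It is trivial because $H^1(Z;\mathbb R)=0$. Choose a section.

Sheaves satisfy descent, and the objects in the chosen classes have discrete local automorphism group $\mathbf k^\times$. So these objects form a $\mathbf k^\times$-gerbe on $Z$. Since $H^2(Z;\mathbf k^\times)=0$, the gerbe has a global object $\mathcal G$. On a ball, any two objects of the gerbe are isomorphic. ∎

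## 6. Action windows

### 6.1. The transport functor

Fix open sets $U_1\Subset U_2\Subset U_3\Subset U$, with $U_2$ and $U_3$ admissible. Take $r$ so small that $Z$ contains the $3r$-neighborhood of $U_2^a\times U_2$, and let $\Omega_0$ be the open $r$-neighborhood of $U_2^a\times U_2$. Let $\delta=O(\sqrt\eta)$ bound the radii of the wave packets centered in $\overline Z$, and assume $\delta<r/4$.

For $O\subset Z$ open, define
$$\Pi_OF=\Gamma_c\big(O\times\mathbb R;E\otimes\langle E',F\rangle\big),\qquad\Phi_OF=\Gamma_c\big(O\times\mathbb R;\mathcal G\otimes\langle E',F\rangle\big).$$
Put $\Phi=\Phi_Z$. This functor is $\mathcal T(\mathrm{pt})$-linear and preserves colimits, so it has a right adjoint $\Psi$.

By (T3) and (T4), $\mathrm{MS}(\mathcal G_{z,u})\subset\tilde h(\overline B(z,\delta))$. Write $Z^+$ for the closed $\delta$-neighborhood of $Z$. Then (T1) and (T2) give
$$\mathrm{MS}(\Phi F)\subset\tilde h\big(\{z\in Z^+:\mathrm{dist}(z,\mathrm{MS}(F))\le2\delta\}\big).\tag{4}$$

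Suppose $O=B(z_0,r)\subset Z$, and absorb the shifts of Proposition 5.2 into the $K_\nu$. For small $\eta$ we have the following local description of $\Phi$.

- **(a)** $d(K_\nu\Pi_OF,\Phi_OF)\to0$.
- **(b)** The cone of $\Pi_OF\to F\otimes\beta_\eta$ has microsupport disjoint from $B(z_0,r/2)$. The cone of $\Phi_OF\to\Phi F$ has microsupport disjoint from $\tilde h(B(z_0,r/2))$.
- **(c)** Both cones vanish if $\mathrm{MS}(F)\subset B(z_0,r/2)$.

Indeed, (a) is Proposition 5.2. By Lemma 4.1, both cones are integrals over parameters outside $O$. So (b) follows from (T1), and (c) from (T2).

**Lemma 6.1.** *Let $\Omega\subset\Omega_0$ be open. Then $\Phi$ takes objects with microsupport disjoint from $\Omega$ to objects with microsupport disjoint from $\tilde h\Omega$, and $\Psi$ does the reverse. Consequently*
$$\mathrm{Hom}_{\tilde h\Omega}(\Phi F,G)\cong\mathrm{Hom}_\Omega(F,\Psi G),$$
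*naturally in $\Omega$, $F$ and $G$.*

*Proof.* Let $O=B(z_0,r)\subset Z$ and $z_0\notin\mathrm{MS}(F)$. By (b), the compact set $\mathrm{MS}(\Pi_OF)\subset\overline B(z_0,r+\delta)$ misses $z_0$. Its images under $g_\nu$ eventually miss a fixed neighborhood of $\tilde h(z_0)$. By (a), (b) and (T4), $\tilde h(z_0)\notin\mathrm{MS}(\Phi F)$. This proves the claim for $\Phi$.

Combined with (4), it also shows that $\mathrm{MS}(\Phi F)\subset\tilde h(\mathrm{MS}(F))$ whenever $\mathrm{MS}(F)$ is a compact subset of $\Omega_0$. The claim for $\Psi$ follows by adjunction and (T2).

Thus $\Phi$ preserves both parts of the semiorthogonal decomposition in (T1). Hence $\Phi P_\Omega\cong P_{\tilde h\Omega}\Phi$, which gives the last assertion. ∎

### 6.2. The diagonal

Let $\Lambda=\mathrm{MS}(\Delta)$, which we identify with $T^*Q$. A point in the domain of $\tilde h$ lies on $\Lambda$ if and only if its image does. Fix $z_0\in U_1\subset\Lambda$, and choose the approximations near $z_0$ in the form $\varphi^a\times\varphi$, decreasing $r$ at the outset if necessary.

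**Proposition 6.2.** *There is $\ell_0>0$ such that, for $0<\eta<\ell<\ell_0$ and after one overall shift of $\mathcal G$,*
$$\begin{aligned}\Phi\Delta\otimes\beta_\ell^{\otimes2}&\cong\Delta\otimes\beta_\eta\otimes\beta_\ell^{\otimes2}&&\text{in }\mathcal T\big(Y;\tilde h(U_1^a\times U_1)\big),\\ \Psi\Delta\otimes\beta_\ell^{\otimes2}&\cong\Delta\otimes\beta_\eta^\vee\otimes\beta_\ell^{\otimes2}&&\text{in }\mathcal T\big(Y;U_1^a\times U_1\big).\end{aligned}$$

*Proof.* Let $(F,b)$ be either $(\Phi\Delta,\beta_\eta)$ or $(\Psi\Delta,\beta^\vee_\eta)$. To treat the two cases together, let $U'_i,\Omega'_0,z'_0$ denote $U_i,\Omega_0,z_0$ in the second case, and their images under $h$ or $\tilde h$ in the first.

*Step 1: a local system.* The set $\mathrm{MS}(F)$ lies within distance $\delta'$ of a fixed compact subset of $\Lambda$, where $\delta'\to0$ as $\eta\to0$. For $\Phi\Delta$ this follows from (4) and uniform continuity. For $\Psi\Delta$, observe that by (4) and (T2), $\mathrm{Hom}(\Phi G,\Delta)=0$ whenever $\mathrm{MS}(G)$ is compact and further than $2\delta$ from $\Lambda\cap Z^+$. Moreover, $\mathrm{MS}(F)\cap\Omega'_0\subset\Lambda$ by Lemma 6.1.

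In particular $F$ is supported near the diagonal of $Q\times Q$, and we regard it as an object on $TQ$. Let $\widehat F\in\mathcal T(T^*Q)$ be its Fourier transform, and note that $\widehat\Delta$ is the constant sheaf. For small $\delta'$, the microsupport of $\widehat F$ over $U'_2$ lies in the zero section. By (T5), $\widehat F|_{U'_2}$ is a local system, with some fiber $b'\in\mathcal T(\mathrm{pt})$.

*Step 2: its fiber.* Let $G$ be the inverse Fourier transform of $\mathbf k_{|y|^2\le t<\ell}$, where $y$ are coordinates on $T^*Q$ centered at $z'_0$. Its microsupport is within $O(\sqrt\ell)$ of $z'_0$. Up to the same degree shift,
$$\mathcal Hom(G,F)=b'\otimes\beta_\ell^\vee,\qquad\mathcal Hom(G,\Delta)=\beta_\ell^\vee .$$

Take $O=B(z_0,r)$ and write $K_\nu\Delta=T_{c_\nu}\Delta[m_\nu]$. In the first case, (a), (b) and (T2) show that $\mathcal Hom(G,\Phi\Delta)$ is the limit of
$$\mathcal Hom(G,K_\nu\Pi_O\Delta)=\mathcal Hom\big(G,T_{c_\nu}\Delta[m_\nu]\otimes\beta_\eta\big).$$
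The equality holds because $g_\nu(B(z_0,r/2))$ eventually contains $\mathrm{MS}(G)$. These objects are shifts of one nonzero finite barcode, so $(c_\nu,m_\nu)$ converges. Shift $\mathcal G$ so that the limit is $(0,0)$.

In the second case, (a) and (c) show that $\mathcal Hom(G,\Psi\Delta)=\mathcal Hom(\Phi G,\Delta)$ is the limit of
$$\mathcal Hom(K_\nu G\otimes\beta_\eta,\Delta)=\mathcal Hom(G,K_\nu^{-1}\Delta\otimes\beta_\eta^\vee).$$
In both cases $d(b'\otimes\beta_\ell,\,b\otimes\beta_\ell)=0$. By Lemma 3.1 and (1),
$$b'\otimes\beta_\ell\cong b\otimes\beta_\ell\cong b\oplus T_\ell b[-1].$$
Since $\ell>\eta$, there are no morphisms of any degree between the two summands. So the automorphism group is the discrete group $(\mathbf k^\times)^2$. As $H^1(U_2';\mathbf k^\times)=0$, the local system is trivial:
$$\widehat F\otimes\beta_\ell\cong\widehat\Delta\otimes b\otimes\beta_\ell\quad\text{over }U'_2.\tag{5}$$

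*Step 3: cutting off.* Fix a smooth function $\rho:T^*Q\to[0,1]$, compactly supported in $U'_2$ and equal to $1$ on a neighborhood $U''$ of $\overline{U'_1}$. Tensoring (5) with $C_\rho=\mathbf k_{0\le t<\ell\rho}$ gives an isomorphism on all of $T^*Q$.

There is a natural map from $C_\rho$ to the constant family $\beta_\ell$, whose cone vanishes over $U''$. Tensor this cone with either side of (5). The result has microsupport over the complement of $U''$. That microsupport lies within $O(\delta'+\ell)$ of the zero section, and inside the zero section away from a fixed compact set.

Transforming back and extending by zero to $Y$, we obtain objects whose microsupport misses $U_1'^a\times U'_1$, provided $\delta'$ and $\ell$ are small. So in the quotient category we may replace $C_\rho$ by $\beta_\ell$. ∎

For a functor $c\mapsto G^c$ from $\mathbb R$ to complexes, put $(G/a)^c=\mathrm{cone}(G^{c-a}\to G^c)$. Write $G^\flat=((G/\eta)/\ell)/\ell$.

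**Theorem 6.3.** *For $0<\eta<\ell<\ell_0$ there is an isomorphism $S(hV)^\flat\cong S(V)^\flat$, natural in $c\in\mathbb R$ and in open sets $V\subset U_1$.*

*Proof.* Let $A=\beta_\eta\otimes\beta_\ell^{\otimes2}$ and $\Omega=V^a\times V$. Then $S^c(V)^\flat=\mathrm{Hom}_\Omega(\Delta\otimes A,T_c\Delta)$, and similarly for $hV$. Recall that $\beta_\ell^\vee$ is a shift of $\beta_\ell$. Proposition 6.2 and Lemma 6.1 give
$$\begin{aligned}\mathrm{Hom}_{\tilde h\Omega}(\Delta\otimes A,T_c\Delta)&\cong\mathrm{Hom}_{\tilde h\Omega}(\Phi\Delta\otimes\beta_\ell^{\otimes2},T_c\Delta)\\&\cong\mathrm{Hom}_\Omega\big(\Delta,T_c\Psi\Delta\otimes(\beta_\ell^\vee)^{\otimes2}\big)\\&\cong\mathrm{Hom}_\Omega(\Delta,T_c\Delta\otimes A^\vee).\end{aligned}$$
The last term is $S^c(V)^\flat$. ∎

## 7. Gapped rescaling

**Lemma 7.1.** *Suppose $\lim_{c\to-\infty}G^c=0$. Let $\Gamma\subset\mathbb R$ be stable under subtracting $\eta$ and $\ell$. Then $G$ vanishes on $\Gamma$ if and only if $G^\flat$ does.*

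*Proof.* One direction is clear. Conversely, if $G/a$ vanishes on $\Gamma$, where $a\in\{\eta,\ell\}$, then $G^c=\lim_jG^{c-ja}=0$ for $c\in\Gamma$. The hypothesis on the limit passes to cones, so we may apply this three times. ∎

By (2), the lemma applies to $S(U)$ for every open set $U$, and to cones of maps between such functors.

**Theorem 7.2.** *In the setting of Theorem II, $H^*S^c(hV^\circ)\cong SH^{<c}(V)$, naturally in regular pairs $(V,c)$ with $V\subset X_0$.*

*Proof.* Put $M(V,c)=H^*S^c(hV^\circ)$ and $N(V,c)=H^*S^c(V^\circ)$. By Theorem 3.2, it suffices to compare $M$ with $N$. The set $X_0$ is exhausted by interiors of domains, which are admissible. So Theorem 6.3 applies to every $U_1\Subset X_0$.

*Step 1: small actions.* By Theorems 3.2 and 6.3 and Lemma 7.1, $S^c(hV^\circ)=0$ for $c<0$. For $0<c<\eta$, the operation $\flat$ therefore changes neither $S^c(V^\circ)$ nor $S^c(hV^\circ)$. Fixing one domain $V_1\subset X_0$ and one small $\eta$, we obtain a natural isomorphism
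$$M(V,c)\cong N(V,c)\qquad\text{for }V\subset V_1,\quad0<c<\eta.\tag{6}$$

*Step 2: gaps persist.* Fix a regular pair $(V,c)$. We claim that
$$M(aV,c')\to M(a'V,c'')\tag{7}$$
is an isomorphism whenever $a\ge a'$ are close to $1$ and $c'\le c''$ are close to $c$.

Apply Theorem 6.3 to a neighborhood of $V$. The periods form a closed nowhere dense set. So we may choose a new pair $\eta<\ell$ such that the discrete set
$$\Gamma=\{c-i\eta-j\ell:\ i,j\in\mathbb Z_{\ge0}\}$$
contains neither $0$ nor a period of $\partial V$. Define
$$G^x=\mathrm{cone}\big(S^{x+c'-c}(h(aV^\circ))\to S^{x+c''-c}(h(a'V^\circ))\big),$$
and define $G_0$ by the same formula without $h$.

Only finitely many elements of $\Gamma$ are positive, and the others are bounded away from zero. By Theorem 3.2, $G_0$ therefore vanishes on $\Gamma$ when the perturbation is small. Theorem 6.3 gives $G^\flat\cong G_0^\flat$, so $G$ vanishes on $\Gamma$ by Lemma 7.1. In particular $G^c=0$, which is the claim.

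*Step 3: rescaling.* Every pair on the ray $a\mapsto(aV,ac)$, $0<a\le1$, is regular. For nearby $a<a'$, both arrows in
$$M(aV,ac)\longrightarrow M(aV,a'c)\longleftarrow M(a'V,a'c)$$
are isomorphisms, by (7). By functoriality these zigzags compose consistently, so they trivialize $M$ along the ray. The same holds for $N$.

For small $a$ we have $aV\subset V_1$, and $ac$ lies in the range of (6). Hence
$$M(V,c)\cong M(aV,ac)\cong N(aV,ac)\cong N(V,c).$$
Since (6) is natural, the composite does not depend on $a$. If $V\supset V'$ and $c\le c'$, the maps from $(aV,ac)$ to $(aV',ac')$ commute with the zigzags and with (6). This proves naturality. ∎

## 8. Invariance of symplectic cohomology

**Lemma 8.1.** *Let $W,W'$ be stably polarizable Liouville manifolds of equal dimension. For some $j$, both $W\times\mathbb C^j$ and $W'\times\mathbb C^j$ embed exactly, as open subsets, in the cotangent bundle of one closed connected manifold $Q$.*

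*Proof.* Suppose $TW$ is stably $\xi\otimes\mathbb C$, and let $\xi'$ be a real bundle of large rank that is stably inverse to $\xi$. Let $\pi:B\to2D$ be its disc bundle over $2D$, where $D\subset W$ is a domain.

Sending $x\in D$ to the covector $\pi^*\lambda_x$ at the point $x$ of the zero section embeds $D$ in $T^*B$, and pulls the canonical form back to $\lambda$. The symplectic normal bundle is stably $\overline{TW}\oplus(\xi'\otimes\mathbb C)$. It is thus stably trivial, and trivial because its rank is large.

The symplectic neighborhood theorem now embeds a neighborhood of $D\times\{0\}\subset W\times\mathbb C^j$ in $T^*B^\circ$. This embedding is exact, since it is exact on $D\times\{0\}$. Add the differential of a compactly supported function to the canonical form, so that the two Liouville forms agree on a small domain. The Liouville flows then extend the embedding to all of $W\times\mathbb C^j$.

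Do the same for $W'$, with the same $j$, obtaining $B'$. Take $Q$ to be a connected sum of the doubles of $B$ and $B'$, formed away from $B$ and $B'$. ∎

**Theorem 8.2.** *Theorem I holds.*

*Proof.* Let $h:W\to W'$ be a symplectic homeomorphism. Using Lemma 8.1, regard $\hat h=h\times\mathrm{id}$ as a topological symplectic embedding of $W\times\mathbb C^j\subset T^*Q$ into $T^*Q$.

*Step 1: recovering $SH^*(W)$ from the stabilization.* Fix a smooth nondecreasing function $\chi$ that vanishes near $0$, satisfies $\chi(s)\le s$, and equals $s$ for $s\ge1$. For a domain $D\subset W$ and $R>0$, put
$$V(D,R)=\{\chi(r_D)+\pi|v|^2/R\le2\}\subset W\times\mathbb C^j .$$
This is a domain, increasing in $D$ and $R$. Writing $B(R)$ for the ball of capacity $R$, we have
$$D\times B(R)\subset V(D,R)\subset2D\times B(2R).$$
Its radial function lies between $f/4$ and $f/2$, where $f=r_D+\pi|v|^2/R$.

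Floer cohomology and continuation maps are also defined for Hamiltonians that are split at infinity, and the Künneth formula holds for them [O; M2, §4; Gr]. For $0<a<R$, the Floer cohomology of $a\pi|v|^2/R$ is $\mathbf k$ in degree $0$. Hence $HF^*(af)\cong SH^{<a}(D)$, compatibly with continuation in $a$, $D$ and $R$.

Define
$$\mathcal N(D,c)=\lim_{R\in\mathbb N}SH^{<c}(V(D,R)).$$
Here and below $c$ avoids a meagre set, so that all pairs which occur are regular. Continuation gives maps
$$SH^{<c/5}(D)\to\mathcal N(D,c)\to SH^{<c}(D)\to\mathcal N(D,5c),$$
whose consecutive composites are the structure maps. Therefore $\mathrm{colim}_c\,\mathcal N(D,c)=SH^*(W)$, naturally in $D$, and the two filtrations agree up to a constant factor. The same applies to $W'$.

*Step 2: interleaving.* Choose domains $D_0,D_2\subset W$ and $D_1,D_3\subset W'$ with
$$h(2D_0)\subset D_1,\qquad2D_1\subset h(D_2),\qquad h(2D_2)\subset D_3 .$$
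Then, for every $R$,
$$\hat hV(D_0,R)\subset V(D_1,2R)\subset\hat hV(D_2,4R)\subset V(D_3,8R).$$
Apply $H^*S^c$ to the interiors. Use Theorem 7.2 for the first and third sets, and Theorem 3.2 for the second and fourth. Passing to the limit over $R$ gives maps
$$\mathcal N(D_3,c)\to\mathcal N(D_2,c)\to\mathcal N(D_1,c)\to\mathcal N(D_0,c),$$
which preserve degree and are compatible with $c$. By naturality, both composites of two consecutive arrows are continuation maps.

In the colimit over $c$ we obtain
$$SH^*(W')\to SH^*(W)\to SH^*(W')\to SH^*(W),$$
in which both consecutive composites are identities. The middle map is therefore an isomorphism, with inverse the last map. Both preserve the filtrations defined by $\mathcal N$, and so distort the action filtrations by at most a constant factor. ∎
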